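\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ranking}{\textsf{Ranking}}

\title{A $9/16$ Approximation for Edge-weighted Oblivious Matching\\ on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the oblivious matching problem, an algorithm probes vertex pairs of a graph whose edges are hidden, and must accept every edge that it finds between two unmatched vertices.
On edge-weighted bipartite graphs, the $1-1/e$ approximation of Tang, Wu and Zhang (2020) has since been improved to $0.698$.
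On edge-weighted general graphs, the best ratio has remained $0.5014$, barely above the $1/2$ of Greedy.

We show that a simple weighted version of \ranking{} is $9/16=0.5625$-approximate on every edge-weighted graph.
This exceeds even the best ratio known for unweighted general graphs, the $0.560$ of Derakhshan and Yu (2026).
With unit weights the algorithm is the classical \ranking{} algorithm, and we prove that it is then $3/5$-approximate.
Both proofs can be checked by hand.
\end{abstract}

\section{Introduction}

In applications such as kidney exchange, testing whether two parties are compatible commits us to matching them if they are.
The following problem captures this constraint without any distributional assumption.

\paragraph{Oblivious Matching.}
A graph $G=(V,E)$ is fixed in advance.
The algorithm is given $V$ and a weight $w_{uv}\ge 0$ for every pair of vertices, but it is not given $E$.
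It probes the pairs in an order of its choice.
If a probed pair is an edge and both endpoints are still free, the pair joins the matching for good.
An algorithm is $\Gamma$-approximate if, on every instance, its expected weight is at least $\Gamma$ times the maximum weight of a matching.

\medskip

Probing the heaviest pairs first is $1/2$-approximate, and randomization is needed to do better.
On bipartite graphs randomization helps a great deal.
Tang, Wu and Zhang~\cite{TWZ20} adapted the \ranking{} algorithm of Karp et al.~\cite{KVV90} to edge weights and obtained the ratio $1-1/e$.
Huang et al.~\cite{HSWZ25} improved it to $0.659$, and Peng and Tang~\cite{PT26} to $0.698$.
These analyses use the fact that inserting a vertex into a bipartite graph never hurts its neighbors, which already fails in a triangle.
This paper is about general graphs.

\paragraph{Prior Works.}
For unweighted general graphs, Aronson et al.~\cite{ADFS95} were the first to beat $1/2$, by $1/400000$.
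The ratio was raised to $0.523$ and $0.526$ by Chan et al.~\cite{CCWZ18,CCW18}, to $0.531$ by Tang et al.~\cite{TWZ23}, to $0.5469$ by Derakhshan et al.~\cite{DRSY26}, and to $0.560$ by Derakhshan and Yu~\cite{DY26}.
With weights, the best ratios are $0.5015$ for vertex weights~\cite{CCW18} and $0.5014$ for edge weights~\cite{TWZ23}.
No algorithm is better than $0.7583$-approximate~\cite{HSWZ25}.

In the stochastic version of the problem, edges exist independently with known probabilities.
For general graphs, Costello et al.~\cite{CTT12} obtained $0.573$ without weights.
With edge weights, Fu et al.~\cite{FTWWZ21} obtained $8/15$, and MacRury and Ma~\cite{MM24} obtained $0.535$.

\subsection{Our Results}

Our algorithm gives each vertex $v$ a uniform random rank $r_v\in[0,1]$, and probes the pairs in decreasing order of $w_{uv}\sqrt{(1-r_u)(1-r_v)}$.
It belongs to the Quadratic Ranking family, which Huang et al.~\cite{HSWZ25} introduced for bipartite graphs.

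\begin{theorem}\label{thm:weighted}
The weighted \ranking{} algorithm is $9/16$-approximate for edge-weighted oblivious matching on general graphs.
\end{theorem}

With unit weights the algorithm is the classical \ranking{}, and we can say more.

\begin{theorem}\label{thm:unweighted}
\ranking{} is $3/5$-approximate on unweighted general graphs.
\end{theorem}

Both guarantees hold for every edge set, so they can be averaged over any distribution.

\begin{corollary}
For stochastic matching on general graphs, the ratios $9/16$ with edge weights and $3/5$ without weights are achievable, even if the edges are arbitrarily correlated and their distribution is unknown.
\end{corollary}

Our starting point is two observations of Derakhshan et al.~\cite{DRSY26} about unweighted \ranking{}; see also~\cite{DY26}.
A vertex that loses its match falls back to a \emph{backup}, and the match can be demoted as far as the backup without changing the outcome.
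They apply these to one endpoint of an optimal edge $(u,v)$ and then insert the other endpoint.

We use them at both endpoints.
This cannot be done simultaneously, since demoting the match of $v$ changes the options of $u$.
We therefore split the loss on $(u,v)$ into two charges, each of which can be bounded by resampling a single vertex.
The square root makes the resampled distribution scale invariant, which is how we handle arbitrary weights.
For Theorem~\ref{thm:unweighted} we add an exchange argument.
If $v$ loses its match to a third vertex, then under a suitable condition, swapping the ranks of these two gives an outcome in which both $u$ and $v$ are matched, and the swap is invertible.
Neither proof uses the payments to victims of~\cite{TWZ23,DY26}.

We do not claim that either ratio is tight.
Whether $1-1/e$ can be reached on general graphs remains open.

\section{\ranking{} on Edge-weighted General Graphs}\label{sec:weighted}

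\paragraph{Weighted \ranking{} Algorithm.}
The vertices draw independent uniform ranks $r_v\in[0,1]$.
The \emph{multiplier} of $v$ is $g_v=\sqrt{1-r_v}$.
The pairs of positive weight are probed in decreasing order of $g_ug_vw_{uv}$.

\medskip

Each multiplier has distribution $\dd F(x)=2x\dd x$ on $[0,1]$.
We discard edges of weight zero, and ignore ties and other events of probability zero.
Let $M(H)$ be the output on an induced subgraph $H$.
Runs on different subgraphs use the same ranks, so they can be compared step by step.
A deleted vertex is never free.
We write $a_+=\max\{a,0\}$.

We work in the randomized primal-dual framework of Devanur et al.~\cite{DJK13}.
The form below follows by summing over the optimal edges.

\begin{lemma}\label{lem:dual}
Suppose that non-negative gains $\{\alpha_v\}_{v\in V}$ always sum to the weight of $M(G)$, and that $\E[\alpha_u+\alpha_v]\ge\Gamma w_{uv}$ for each edge $(u,v)$ of a fixed maximum weight matching.
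Then the algorithm is $\Gamma$-approximate on $G$.
\end{lemma}

\paragraph{Gain Sharing.}
If $v$ is matched to $z$, let $\alpha_v=w_{vz}(1-g_v+g_z)/2$.
Unmatched vertices gain nothing.
The two gains on a matched edge sum to its weight.
We call $w_{vz}g_z$ the \emph{value} of $z$ to $v$.
With $h(y)=1-y/2$, a match of value $B$ gives
\begin{equation}\label{eq:gain}
\alpha_v=\frac{B+(1-g_v)w_{vz}}2\ \ge\ h(g_v)\,B .
\end{equation}

We need the standard alternating path property; see, e.g., \cite{CCWZ18}.

\begin{lemma}[Alternating Path]\label{lem:path}
Let $z_1$ be a vertex of $H$.
At every step, exactly one vertex is free in just one of the runs on $H$ and $H-z_1$.
The vertices that successively have this property form a path $z_1,p_1,z_2,p_2,\ldots$, whose edges are probed in this order.
During its turn, $z_i$ is free only in the run on $H$, and $p_i$ only in the run on $H-z_1$.
Moreover, $(z_i,p_i)\in M(H)$ and $(p_i,z_{i+1})\in M(H-z_1)$.
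\end{lemma}
\begin{proof}
A probe has different outcomes in the two runs only if it is an edge from the exceptional vertex to a vertex that is free in both.
The latter then becomes the exceptional vertex.
\end{proof}

\paragraph{Options and Backups.}
From now on, fix an optimal edge $(u,v)$ and scale the weights so that $w_{uv}=1$.
Let $H=G-u-v$, $x=g_u$ and $y=g_v$.
Our goal is to bound the expected \emph{loss} $\ell=1-\alpha_u-\alpha_v$.

A neighbor $z\in H$ of $v$ is an \emph{option} of $v$ if it is free in the run on $H$ at the step where $(v,z)$ is probed.
Let $B$ be the value of the best option of $v$, or $0$ if there is none.
Define $B^{-z}$ in the same way, with $H-z$ in place of $H$.
The \emph{backup value} of $v$ is $L=B^{-z}$, where $z$ is the best option; let $L=0$ if there is no option.
None of these depends on $x$.

Define $A$, $A^{-z}$ and $L'$ analogously for $u$.
Raising $x$ moves the probes of $u$ earlier and does not affect the run on $H-z$, so $A^{-z}$ is non-decreasing in $x$.
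We say that $v$ \emph{leads} if $yB>xA$, and that $u$ leads if $xA>yB$.
If nobody leads, then $A=B=0$.
All statements below also hold with $u$ and $v$ interchanged.

\begin{lemma}\label{lem:outcome}
If nobody leads, or if $v$ leads and $B<x$, then $(u,v)\in M(G)$.
If $v$ leads and $B>x$, then $v$ is matched to its best option $z$, and $u$ obtains value $A^{-z}$, where value $0$ means that $u$ is unmatched.
\end{lemma}
\begin{proof}
The runs on $G$ and $H$ agree until $u$ or $v$ is matched.
This happens at the probe with perturbed weight $\max\{xA,yB,xy\}$.
If that probe matches $v$ to $z$, the rest of $M(G)$ is $M(G-v-z)$, in which $u$ takes its best option in $H-z$.
\end{proof}

The next lemma replaces the bipartite monotonicity.
It is the backup property of~\cite{DRSY26,DY26}.

\begin{lemma}[Backup]\label{lem:backup}
For every vertex $z'$ of $H$, we have $B^{-z'}\ge L$.
\end{lemma}
\begin{proof}
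We may assume that $v$ has a best option $z$.
Until $(v,z)$ is probed, $z$ is free in the run on $H$, so the runs on $H$ and $H-z$ make the same matches.
Hence the options of $v$ in $H-z$ are probed after $(v,z)$, and $L\le B$.
If $z$ is also an option in $H-z'$, then $B^{-z'}\ge B\ge L$.
Otherwise, by Lemma~\ref{lem:path}, the runs on $H-z'$ and $H-z$ have the same free vertices when $(v,z)$ is probed.
They coincide afterwards, so every option in $H-z$ is an option in $H-z'$.
\end{proof}

The backup value may be far below $B$.
In that case, however, $B$ is spread over a wide interval.
The first half of the next lemma is a weighted form of the demotion property of~\cite{DRSY26}.
The second half controls what the demotion does to $u$.

\begin{lemma}[Resampling]\label{lem:resample}
Condition on $z$ being the best option of $v$, and on all multipliers other than $x$ and $g_z$.
Then $L$ is determined, and there is a number $W\le w_{vz}$ such that $z$ is an option exactly when $w_{vz}g_z<W$.
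The value $B$ is independent of $x$, and has density $2B/(W^2-L^2)$ on $(L,W)$.
Moreover, for every $x$:
\begin{enumerate}
\item[(a)] if $(u,z)\in E$ and $w_{uz}x>w_{vz}y$, then $v$ does not lead;
\item[(b)] otherwise, $v$ leads if and only if $yB>xA^{-z}$, and $A=A^{-z}$ whenever $v$ does not lead.
\end{enumerate}
\end{lemma}
\begin{proof}
While $z$ is free, the run on $H$ agrees with the run on $H-z$, which does not depend on $g_z$.
So $z$ fails to be an option exactly when it has a neighbor $p\in H$ such that $(z,p)$ is probed before $(z,v)$, and $p$ is free at that step in the run on $H-z$.
The first condition is $w_{zp}g_p>w_{vz}y$, which does not involve $g_z$.
The second is preserved when $g_z$ increases.
This gives the threshold $W$.
An option $z$ is the best one exactly when $w_{vz}g_z>B^{-z}=L$.
The density of $B$ now follows from that of $g_z$.

In case (a), $(u,z)$ is probed before $(v,z)$, so $z$ is an option of $u$ and $xA>yB$.
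In case (b), the options of $u$ probed before $(v,z)$ do not include $z$, and are the same in $H$ and $H-z$.
\end{proof}

\paragraph{Charging the Loss.}
Let $N(x)=0.77\,(x-0.58)_+$ and $\sigma_x(B)=\min\{1,B/x\}$.
Define
\[
s=\begin{cases}\sigma_x(B)&\text{if $v$ leads,}\\ \sigma_x(L)&\text{otherwise,}\end{cases}
\qquad\qquad
t=\begin{cases}\sigma_y(A)&\text{if $u$ leads,}\\ \sigma_y(L')&\text{otherwise.}\end{cases}
\]
Thus $s$ compares the value that $v$ can secure in $H$ with the value of $u$ to $v$.
The \emph{charges} are
\begin{align*}
\chi_v&=N(x)(1-s)-N(y)(1-t)+\one[v\text{ leads}]\big(\ell-(1-x)(1-y)\big),\\
\chi_u&=N(y)(1-t)-N(x)(1-s)+\one[u\text{ leads}]\big(\ell-(1-x)(1-y)\big).
\end{align*}
In words, the leader bears the loss beyond $(1-x)(1-y)$, and a vertex with poor options takes over part of the charge of its partner.
Since $\ell=0$ when nobody leads, and $\E[1-x]=\E[1-y]=1/3$,
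\begin{equation}\label{eq:loss}
\E[\ell]\le\frac19+\E[\chi_u]+\E[\chi_v].
\end{equation}

We now bound the charge by a quantity that does not depend on the graph.
For $0\le L<W$, let $\E_B$ denote expectation under the density in Lemma~\ref{lem:resample}, and define
\begin{align*}
D_x(B)&=\one[B>x]\Big(1-\frac{B+(1-y)W}{2}\Big)-(1-x)(1-y)-N(x)\big(\sigma_x(B)-\sigma_x(L)\big),\\
\Phi_y(L,W,\xi)&=\int_0^1N(x)\big(1-\sigma_x(L)\big)\dd F(x)+\int_0^\xi\big(\E_B[D_x(B)]-N(y)\big)\dd F(x).
\end{align*}
Let $\rho(y)$ be the supremum of $\Phi_y(L,W,\xi)$ over $0\le L<W$ and $0\le\xi\le\min\{1,W\}$.

\begin{lemma}\label{lem:charge}
We have $\E[\chi_v\mid y]\le\rho(y)$.
\end{lemma}
\begin{proof}
Given that $v$ has no option, $\chi_v\le N(x)$, whose mean is $\Phi_y(0,1,0)$.
Otherwise, condition as in Lemma~\ref{lem:resample}, and write
\[
\chi_v=N(x)\big(1-\sigma_x(L)\big)-N(y)(1-t)+\one[v\text{ leads}]\cdot R,
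\]
where $R=\ell-(1-x)(1-y)-N(x)(\sigma_x(B)-\sigma_x(L))$.

Let $\tau(x)=1$ if $x>W$ or case (a) of Lemma~\ref{lem:resample} applies, and let $\tau(x)=\sigma_y(A^{-z})$ otherwise.
The function $\tau$ is non-decreasing and does not depend on $B$.
We claim that for every $x$,
\begin{equation}\label{eq:cell}
\E_B[\chi_v]\le N(x)\big(1-\sigma_x(L)\big)+\big(1-\tau(x)\big)\big(\E_B[D_x(B)]-N(y)\big).
\end{equation}
This implies the lemma, because $1-\tau$ is a mixture of indicators of intervals $[0,\xi]$ with $\xi\le\min\{1,W\}$.

In case (a), $v$ never leads.
If $x>W$ and $v$ leads, then $B<x$, so $\ell=0$ and $R\le0$.
In both situations \eqref{eq:cell} holds.
So assume that $x\le W$ and case (b) applies, and write $\tau=\tau(x)$.
If $v$ leads, then $t=\sigma_y(L')\le\tau$ by Lemma~\ref{lem:backup}.
Otherwise $u$ leads and $A=A^{-z}$, so $t=\tau$.
It remains to prove
\[
\E_B\big[\one[v\text{ leads}]\cdot R\big]\le(1-\tau)\E_B[D_x(B)],
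\]
which we do separately on the two ranges of $B$.

\emph{The range $B>x$.}
By the identity $1-(1-x)(1-y)=h(y)x+h(x)y$ and $W\ge B>x$, we have $D_x(B)\le h(x)y$.
If $v$ leads, then Lemma~\ref{lem:outcome} and \eqref{eq:gain} give $\alpha_v\ge(B+(1-y)W)/2$ and $\alpha_u\ge h(x)A^{-z}\ge\tau h(x)y$.
Therefore
\[
R\le D_x(B)-\tau h(x)y\le(1-\tau)D_x(B).
\]
If $v$ does not lead, then $A^{-z}>y$, so $\tau=1$ and both sides vanish.

\emph{The range $B<x$.}
If $\tau=1$ or $x\le L$, both sides vanish.
Otherwise $v$ leads exactly when $B>\tau x$, and then $\ell=0$ and $R=D_x(B)$.
On this range $D_x$ is non-positive and non-increasing.
Also $\Pr[B>\tau x\mid B<x]\ge1-\tau^2\ge1-\tau$.
Hence
\[
\E_B\big[\one[\tau x<B<x]D_x(B)\big]\le(1-\tau)\E_B\big[\one[B<x]D_x(B)\big].\qedhere
\]
\end{proof}

What is left is elementary calculus, which we carry out in Appendix~\ref{app:calc}.

\begin{lemma}\label{lem:numbers}
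We have $\rho(0)\le0.1169$, $\rho(0.4)\le0.1243$, $\rho(0.58)\le0.1637$ and $\rho(1)\le0.1894$.
\end{lemma}

We can now prove Theorem~\ref{thm:weighted}.
For fixed $(L,W,\xi)$, the function $\Phi_y$ is affine in $y$ on $[0,0.58]$ and on $[0.58,1]$.
So $\rho$ is convex on each of these intervals, and lies below the piecewise linear interpolation of the four bounds.
Integrating the interpolation against $2y\dd y$ gives
\[
\E[\chi_v]\le\frac{0.16}{3}\cdot0.1169+\frac{0.5684}{3}\cdot0.1243+0.396\cdot0.1637+0.3612\cdot0.1894<0.1631 .
\]
The same holds for $\chi_u$.
By \eqref{eq:loss}, $\E[\alpha_u+\alpha_v]\ge\frac89-0.3262>\frac9{16}$, and Lemma~\ref{lem:dual} completes the proof.

\section{\ranking{} on Unweighted General Graphs}

Now let all weights be $1$.
Of two edges at a common vertex, the one whose other endpoint has the smaller rank is probed first.
By induction along the probing order, $M(G)$ is the unique \emph{stable} matching: every edge outside it has an endpoint whose match has smaller rank than the other endpoint.
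The classical \ranking{} algorithm scans the vertices by rank and matches each free vertex to its free neighbor of smallest rank.
Its output is stable, so the two algorithms coincide.

We keep the edge $(u,v)$, the graph $H$, and Lemmas~\ref{lem:dual}--\ref{lem:resample}, none of which depends on the choice of gains.
When $L=0$, Lemma~\ref{lem:resample} says that the rank of the best option $z$ is uniform on $(\theta,1)$, where $\theta=1-W^2$.
We call $\theta$ the \emph{marginal rank}: with the other ranks fixed, $z$ is an option exactly when $r_z>\theta$.

\paragraph{Gain Sharing.}
If $v$ is matched to $z$, let $\alpha_v=\frac12+\varphi(r_v)-\varphi(r_z)$, where
\[
\varphi(r)=\min\Big\{\frac13,\ \frac1{5(1-r)}\Big\}.
\]
The gains are non-negative and sum to $1$ on each matched edge.
As before, $\ell=1-\alpha_u-\alpha_v$.

\medskip

We first describe how a vertex with an option can end up unmatched.

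\begin{lemma}\label{lem:blocked}
Suppose that $v$ has best option $z$ but is unmatched in $M(G)$.
Then $L=0$, $r_u<r_v$, and $u$ is matched to its best option $z_1$, which satisfies $r_{z_1}<r_v$.
If $z_1\ne z$, then in addition:
\begin{enumerate}
\item[(a)] $z$ is matched in $M(G)$ to a vertex $p$ with $r_u<r_p<r_v$;
\item[(b)] every neighbor $p'\neq z_1$ of $z$ with $r_p<r_{p'}<r_v$ is matched in $M(G)$ to a vertex of rank smaller than $r_z$;
\item[(c)] $r_{z_1}\le\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:outcome}, $u$ leads and is matched to $z_1$, with $r_{z_1}<r_v$ and $B^{-z_1}=0$.
So $L=0$ by Lemma~\ref{lem:backup}, and $M(G)=M(H-z_1)\cup\{(u,z_1)\}$.
If $z_1=z$, then $r_u<r_v$ because $u$ leads.

Suppose that $z_1\ne z$.
When $(v,z)$ is probed, $z$ is free in the run on $H$ but not in the run on $H-z_1$.
Hence $z=z_k$ for some $k\ge2$ on the path of Lemma~\ref{lem:path}.
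The edges of the path $u,z_1,p_1,\ldots,p_{k-1},z_k,v$ are probed in this order, so
\[
r_u<r_{p_1}<\dots<r_{p_{k-1}}<r_v\qquad\text{and}\qquad r_{z_1}<\dots<r_{z_k}.
\]
This proves (a) with $p=p_{k-1}$.

The edge $(z,p')$ in (b) is probed between $(z,p)$ and $(z,v)$.
During this period $z$ stays free in the run on $H$, and the two runs differ only at $z$.
So $p'$ is already matched in both runs, which proves (b).

Finally, $(z_{k-1},p)$ is matched in the run on $H$ while $z$ is free, so it belongs to $M(H-z)$.
Suppose that we gave $z$ a rank below $r_{z_{k-1}}$.
Then $(z,p)$ would be probed before both $(z_{k-1},p)$ and $(z,v)$, and $z$ would be matched at that step or earlier.
So $z$ would not be an option, and $\theta\ge r_{z_{k-1}}\ge r_{z_1}$.
\end{proof}

Let $S_v$ be the event that the hypothesis of Lemma~\ref{lem:blocked} holds with $z_1\ne z$ and $r_{z_1}<r_u$.
Let $T$ be the event that $u$ and $v$ are both matched, but not to each other.
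We show that $T$ can pay for $S_v$.

\begin{lemma}[Exchange]\label{lem:exchange}
There is a measure-preserving injection from $S_v$ into $T\cap\{r_u<r_v\}$ that leaves $r_u$ unchanged.
\end{lemma}
\begin{proof}
Take a rank vector $r\in S_v$, and let $r'$ be obtained by swapping the ranks of $v$ and $p$.
Let $M$ be the output under $r$.
As $v$ is unmatched, $M$ is also the stable matching of $G-v$.

Within $G-v$, the swap only raises the rank of $p$ from $r_p$ to $r_v$.
Stability can then fail only at an edge $(z,p')$ with $r_p<r_{p'}<r_v$.
Here $p'\neq z_1$, since $r_{z_1}<r_u<r_p$, and so Lemma~\ref{lem:blocked}(b) rules out a failure.
Thus $M(G-v)=M$ under $r'$ as well.

We check that $r'\in T\cap\{r_u<r_v\}$.
We have $r'_u=r_u<r_p=r'_v$.
Under $r'$, the edge $(v,z)$ makes $M$ unstable in $G$.
Hence $M(G)\ne M(G-v)$, and $v$ is matched.
The best option of $u$ is its match in $M(G-v)$, which is still $z_1$.
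Since $u$ has an option and $r'_u<r'_v$, Lemma~\ref{lem:blocked} with $u$ and $v$ interchanged shows that $u$ is matched.
Since $r'_{z_1}<r'_v$, the pair $(u,z_1)$ is probed before $(u,v)$, so $u$ and $v$ are not matched to each other.

It remains to recover $r$ from $r'$.
By stability under $r$, every neighbor of $v$ is matched in $M$ to a vertex of rank below $r_v$.
So under $r'$, the vertex $p$ has the largest rank among the matches of the neighbors of $v$ in $M(G-v)$.
Hence $r'$ determines $p$, and the map is injective.
It is a transposition of coordinates on each of finitely many pieces, so it preserves measure.
\end{proof}

\paragraph{Charging the Loss.}
Let $\nu(r)=\frac12-\varphi(r)$.
We now define the charge of $v$ by
\[
\chi_v=\varphi(r_z)\,\one[v\text{ leads and is matched to its best option }z]+\nu(r_u)\,\one[v\text{ is unmatched}]-\Big(2\varphi(r_u)-\frac13\Big)\one[S_v],
\]
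and that of $u$ symmetrically.

If $(u,v)$ is matched, then $\ell=0$.
If only $v$ is matched, then $\ell=\varphi(r_z)+\nu(r_v)$.
On $T$, if $v$ leads and is matched to $z$, while $u$ is matched to $z'$, then
\[
\ell=\varphi(r_z)+\varphi(r_{z'})-\varphi(r_u)-\varphi(r_v)\le\varphi(r_z)-\Big(2\varphi(\min\{r_u,r_v\})-\frac13\Big).
\]
So the first two terms of the charges always cover the loss, and on $T$ they leave a surplus of at least $2\varphi(\min\{r_u,r_v\})-\frac13>0$.
Lemma~\ref{lem:exchange} maps $S_v$ and $S_u$ into disjoint parts of $T$, so the expected surplus covers the third terms.
Hence $\E[\ell]\le\E[\chi_u]+\E[\chi_v]$.

\begin{lemma}\label{lem:fifth}
We have $\E[\chi_v]\le1/5$.
\end{lemma}
\begin{proof}
Let $I(a)=\int_0^a\nu(r)\dd r$.
Then $I(1)=\frac3{10}-\frac15\ln\frac53<\frac15$.
Given that $v$ has no option, $\chi_v\le\nu(r_u)$, whose mean is $I(1)$.

Otherwise, condition as in Lemma~\ref{lem:resample} and write $b=r_z$.
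The first term of $\chi_v$ vanishes unless $r_u>b$.
If $L>0$, then $v$ is always matched, so the mean charge is at most $\E[(1-b)\varphi(b)]\le1/5$.

Now let $L=0$, so that $b$ is uniform on $(\theta,1)$.
Let $\eta=\max\{\theta,r_v\}$ if $(u,z)\in E$, and $\eta=\theta$ otherwise.
Put
\[
q=\Pr[b<\eta]=\frac{\eta-\theta}{1-\theta},\qquad
\varepsilon(r)=\frac13-\varphi(r),\qquad
\psi(r)=\Big(3\varepsilon(r)-\frac16\Big)_+ .
\]
Note that $\nu=\frac16+\varepsilon$ and $1-\eta=(1-q)(1-\theta)$.

By Lemma~\ref{lem:resample}(a), the first term of $\chi_v$ vanishes unless $r_u>\max\{b,\eta\}$.
We have $\E[1-\max\{b,\eta\}]=(1-\eta)(1+q)/2$ and $1-\max\{b,\eta\}\ge(1-b)(1-\eta)$.
So the mean of the first term is at most
\begin{equation}\label{eq:first}
\E\Big[\Big(\frac13-\varepsilon(b)\Big)\big(1-\max\{b,\eta\}\big)\Big]
\le q\,\frac{1-\eta}6+(1-q)\int_\theta^1\Big(\frac16-(1-r)\varepsilon(r)\Big)\dd r .
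\end{equation}

The other two terms always sum to at most $\nu(r_u)$, and vanish if $v$ is matched.
Suppose that $r_u>\theta$ and $v$ is unmatched, and apply Lemma~\ref{lem:blocked}.
If $z_1\ne z$, then $S_v$ occurs by part (c), and the two terms sum to at most $\psi(r_u)$.
If $z_1=z$, then $r_u<\eta$ and $b<\eta$.
Thus for $\theta<r_u<\eta$, their mean over $b$ is at most $q\nu(r_u)+(1-q)\psi(r_u)$.
For $r_u>\eta$ it is at most $(1-q)\psi(r_u)$, because either $q=0$, or $r_u>r_v$ and $v$ is matched.
Altogether, these two terms contribute at most
\begin{equation}\label{eq:second}
q\,I(\eta)+(1-q)\Big(I(\theta)+\int_\theta^1\psi(r)\dd r\Big).
\end{equation}

We have $\varepsilon\le\frac2{15}$ everywhere, and $\varepsilon(r)\le\frac1{15}$ for $r\ge\frac14$.
Hence $(1+r)\varepsilon(r)\le\frac16$, which gives $\frac16-(1-r)\varepsilon(r)+\psi(r)\le\nu(r)$.
Also $\nu\ge\frac16$.
So the sum of \eqref{eq:first} and \eqref{eq:second} is at most $qI(1)+(1-q)I(1)<\frac15$.
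\end{proof}

Applying Lemma~\ref{lem:fifth} to both endpoints gives $\E[\alpha_u+\alpha_v]\ge\frac35$.
Theorem~\ref{thm:unweighted} follows from Lemma~\ref{lem:dual}.

\appendix

\section{Proof of Lemma~\ref{lem:numbers}}\label{app:calc}

Write $d=1-y$ and $C(L)=\int_0^12N(x)(x-L)_+\dd x$.
Then $C(0)<0.11682$, and
\[
C(L)=\begin{cases}C(0)-0.135828\,L&\text{if }0\le L\le0.58,\\[2pt]
\frac{0.77}{3}(1-L)^2(L+0.26)&\text{if }0.58\le L\le1.\end{cases}
\]
For $y=0$ we have $D_x(B)\le0$, so $\rho(0)\le C(0)$.
From now on let $y\in\{0.4,0.58,1\}$.
Integrating over $x$ gives
\begin{equation}\label{eq:phi}
\Phi_y(L,W,\xi)=C(L)-K+Q-\xi^2\Big(N(y)+d-\frac{2d\xi}3\Big),
\end{equation}
where
\[
Q=\E_B\Big[\Big(1-\frac{B+dW}2\Big)\min\{B,\xi\}^2\Big],\qquad
K=\int_0^\xi2N(x)\,\E_B\big[(\min\{B,x\}-L)_+\big]\dd x .
\]
We bound $Q$ and $C(L)-K$ by affine functions of $L$, which leaves a problem in $\xi$ alone.
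Let $\Delta_y(\xi)$ be the piecewise linear function through $(0,0)$ and the points $(\xi,\Delta)$ listed for $y$ in Table~\ref{tab}.

\begin{table}[ht]
\centering\small
\begin{tabular}{llrlll}
\toprule
$y$&$\xi$&$\Delta$&coefficients of $P_0$&$c_0$&coefficients of $P_1$\\
\midrule
$1$&$0.5$&$0.18$&$0.17,\ -0.36,\ 0.07,\ 0.166$&$0.7$&$0.69,\ -0.36,\ 0.25$\\
&$0.7$&$0.18$&$0.11,\ -0.36,\ 0.17,\ 0.233$&$0.5$&$0.51,\ -0.36,\ 0.35$\\
&$1$&$0.15$&$0.05,\ -0.3,\ 0.35,\ 0.333$&$0.3$&$0.2,\ -0.3,\ 0.5$\\
\midrule
$0.58$&$0.55$&$0.203$&$0.07425,\ -0.34825,\ 0.303,\ 0.298$&$0.4$&$0.42575,\ -0.2905,\ 0.506$\\
&$0.7$&$0.179$&$0.0375,\ -0.2845,\ 0.465,\ 0.380$&$0.25$&$0.2915,\ -0.211,\ 0.644$\\
&$0.8$&$0.15$&$0.026,\ -0.216,\ 0.586,\ 0.434$&$0$&$0.164,\ -0.132,\ 0.736$\\
&$1$&$0.04$&$0.055,\ 0.025,\ 0.88,\ 0.543$&$0$&$0,\ 0.13,\ 0.92$\\
\midrule
$0.4$&$0.25$&$0.2$&$0.1875,\ -0.3625,\ 0.075,\ 0.158$&$0.7$&$0.7625,\ -0.325,\ 0.275$\\
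&$0.5$&$0.2$&$0.075,\ -0.325,\ 0.35,\ 0.316$&$0.3$&$0.425,\ -0.25,\ 0.55$\\
&$1$&$-0.05$&$0.1,\ 0.25,\ 1.15,\ 0.633$&$0$&$0,\ 0.4,\ 1.1$\\
\bottomrule
\end{tabular}
\caption{Breakpoints of $\Delta_y$ and the polynomials in the proof of Lemma~\ref{lem:spread}. Coefficients are listed by increasing degree. Cubic coefficients are rounded down, and all others are exact.}
\label{tab}
\end{table}

\begin{lemma}\label{lem:spread}
If $L<\xi\le\min\{1,W\}$, then $Q\le\xi^2\big(1-h(y)\xi-(1-L/\xi)\Delta_y(\xi)\big)$.
\end{lemma}
\begin{proof}
Put $m=L/\xi$ and $\delta=1-m$, and write $W/\xi=1+\delta c$ with $c\ge0$.
The variable $Z=B/\xi$ has density $2Z/\Lambda$ on $(m,1+\delta c)$, where $\Lambda=\delta(1+c)(1+m+\delta c)$.
Let $U=\min\{Z,1\}^2$, $\beta_1=\xi/2$, $\beta_2=d\xi/2$ and $\beta=\beta_1+\beta_2=h(y)\xi$.
We must show that $J\ge\delta\Delta_y(\xi)$, where
\[
J=1-\beta-\frac{Q}{\xi^2}=(1-\beta-\beta_2\delta c)\E[1-U]+\beta_1\E[(Z-1)U]+\beta_2\delta c .
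\]
For fixed $m$ and $c$, the right side is affine in $\xi$, and it is non-negative at $\xi=0$.
So it suffices to treat the pairs $(\xi,\Delta)$ in Table~\ref{tab}.
Direct integration gives
\[
\Lambda\E[1-U]=\frac{\delta^2(1+m)^2}2,\qquad
\Lambda\E[(Z-1)U]=\delta^2\Big(c^2+\frac{2\delta c^3}3-\frac{1+2m+3m^2+4m^3}{10}\Big).
\]
Therefore
\begin{align*}
\frac{\Lambda(J-\delta\Delta)}{\delta^2}
={}&\Big[\frac{(1-\beta)(1+m)^2}2-\frac{\beta_1(1+2m+3m^2+4m^3)}{10}\Big]-\frac{\beta_2c\,\delta(1+m)^2}2\\
&+\beta_1\Big(c^2+\frac{2\delta c^3}3\Big)+(\beta_2c-\Delta)(1+c)(1+m+\delta c).
\end{align*}
Let $\kappa_0=\frac{1-\beta}2-\frac{\beta_1}{10}$ and $\kappa_1=\min\{3\kappa_0,\,2(1-\beta)-\beta_1\}$.
Since $m^3\le m^2\le m$, the bracket is at least
\[
\kappa_0(1+2m)+m^2\Big(\frac{1-\beta}2-\frac{7\beta_1}{10}\Big)\ \ge\ (1-m)\kappa_0+m\kappa_1 .
\]
Also $\delta(1+m)^2\le1+m$, and the terms on the second line are affine in $m$.
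So the whole expression is at least $(1-m)P_0(c)+mP_1(c)$, where
\begin{align*}
P_0(c)&=(\kappa_0-\Delta)+\big(\tfrac12\beta_2-2\Delta\big)c+(\beta_1+2\beta_2-\Delta)c^2+\big(\tfrac23\beta_1+\beta_2\big)c^3,\\
P_1(c)&=(\kappa_1-2\Delta)+(\beta_2-2\Delta)c+(\beta_1+2\beta_2)c^2 .
\end{align*}
In $P_0$, use $c^3\ge2c_0c^2-c_0^2c$ with the $c_0$ from Table~\ref{tab}.
Each resulting quadratic, and each $P_1$, either has non-negative coefficients, or has a positive constant term and a negative discriminant.
All are therefore non-negative for $c\ge0$.
\end{proof}

Define
\begin{align*}
f_1(\xi)&=C(\xi)+\xi^2\Big(y-N(y)-\frac{2+y}6\,\xi\Big),\\
f_0(\xi)&=C(0)+\xi^2\Big(y-N(y)-\frac{2+y}6\,\xi-\Delta_y(\xi)\Big)-0.37\,\xi\,(\xi-0.58)_+^2 .
\end{align*}

\begin{lemma}
We have $\Phi_y(L,W,\xi)\le\max\{f_0(\xi),f_1(\xi)\}$.
\end{lemma}
\begin{proof}
If $\xi\le L$, then $K=0$, $C(L)\le C(\xi)$ and $Q\le\xi^2(1-h(y)\xi)$.
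So \eqref{eq:phi} is at most $f_1(\xi)$.

Let $L<\xi$.
For $L<x<\xi$, we have $\Pr[B<x]\le x^2/\xi^2$ and $\E[B\mid B<x]\ge(L+x)/2$.
Hence $\E_B[\min\{B,x\}-L]\ge(x-L)(1-\frac{x^2}{2\xi^2})$, and
\[
C(L)-K\le\int_0^\xi N(x)(x-L)_+\frac{x^2}{\xi^2}\dd x+\int_\xi^12N(x)(x-L)_+\dd x .
\]
The right side is convex in $L$, and equals $C(\xi)$ at $L=\xi$.
At $L=0$ it equals
\[
C(0)-\int_0^\xi N(x)\Big(2x-\frac{x^3}{\xi^2}\Big)\dd x\ \le\ C(0)-0.37\,\xi\,(\xi-0.58)_+^2,
\]
since $2a-a^3\ge0.964$ for $a\in[0.58,1]$.
With Lemma~\ref{lem:spread}, this bounds \eqref{eq:phi} by $(1-\frac L\xi)f_0(\xi)+\frac L\xi f_1(\xi)$.
\end{proof}

Both $f_0$ and $f_1$ are piecewise cubic, so their maxima are found by solving quadratic equations.
For $y=1$, the maximum of $f_1$ is below $0.1884$, at $\xi\approx0.833$.
For $y=0.58$ it is below $0.1620$, at $\xi\approx0.807$.
For $y=0.4$ it is $C(0)$.
The pieces of $f_0$ are as follows.

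\begin{center}\small
\begin{tabular}{llll}
\toprule
$y$&range of $\xi$&$y-N(y)-\frac{2+y}6\xi-\Delta_y(\xi)$&upper bound on $f_0(\xi)-C(0)$\\
\midrule
$1$&$[0,0.5]$&$0.6766-0.86\,\xi$&$0.0621$\\
&$[0.5,0.7]$&$0.4966-0.5\,\xi$&$0.07258$\\
&$[0.7,1]$&$0.4266-0.4\,\xi$&$0.0719$\\
\midrule
$0.58$&$[0,0.55]$&$\le0.58-0.799\,\xi$&$0.0453$\\
&$[0.55,0.7]$&$0.289-0.27\,\xi$&$0.0468$\\
&$[0.7,0.8]$&$0.198-0.14\,\xi$&$0.0453$\\
&$[0.8,1]$&$-0.01+0.12\,\xi$&$0.0458$\\
\midrule
$0.4$&$[0,0.25]$&$0.4-1.2\,\xi$&$0.0066$\\
&$[0.25,0.5]$&$0.2-0.4\,\xi$&$0.00741$\\
&$[0.5,1]$&$-0.05+0.1\,\xi$&$0.0062$\\
\bottomrule
\end{tabular}
\end{center}

Adding $C(0)<0.11682$ gives $\rho(1)\le0.1894$, $\rho(0.58)\le0.1637$ and $\rho(0.4)\le0.1243$.
This proves Lemma~\ref{lem:numbers}.

\end{document}
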